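\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\Le{\mathbb{L}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\Db{\mathrm{D}^b}
\def\tors{\mathrm{tors}}
\def\nr{\mathrm{nr}}
\def\alg{\mathrm{alg}}
\def\gr{\operatorname{gr}}
\def\rk{\operatorname{rk}}
\def\Br{\operatorname{Br}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Full exceptional collections and Chow motives\\ of varieties with torsion-free cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
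\maketitle

\begin{abstract}
We construct a smooth projective complex variety with a full exceptional collection whose integral cohomology is torsion-free and spanned by algebraic cycles, but whose integral Chow motive is not of Lefschetz type. The variety has no unramified cohomology in positive degrees and yet has no decomposition of the diagonal. As a consequence of the construction, varieties with a full exceptional collection fall into uncountably many stable birational classes.
\end{abstract}

\section{Introduction}

A full exceptional collection on a smooth projective variety is a categorical substitute for a cell decomposition. It forces the $K$-motive of the variety to be of unit type, that is, a sum of copies of the motive of a point. An actual cell decomposition gives more: the variety is rational and its integral Chow motive is of Lefschetz type, that is, a sum of powers of the Lefschetz motive. Orlov conjectured that a full exceptional collection implies rationality. Bernardara and Tabuada~\cite{BT} and Gorchinskiy~\cite{G} asked whether a $K$-motive of unit type implies a Chow motive of Lefschetz type. Over $\C$ this holds up to dimension three by~\cite[Theor.\,2.1]{G}, and a key step of the proof is that cohomology has no torsion.

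Recently Lin, Zhang, and Zhang~\cite{LZZ} refuted both implications. They found complex fourfolds with a full exceptional collection and with $H^3(X,\Z)\simeq\Z/2$. These fourfolds are models of a single function field, and the obstruction is a torsion class in cohomology. This leaves room for the hope that the failure is only topological.

\medskip

\begin{itemize}
\item[]{\it {\sc Question.} Let $X$ be a smooth projective complex variety with a full exceptional collection. Suppose that $H^*(X,\Z)$ is torsion-free and spanned by algebraic cycles. Is the Chow motive of $X$ of Lefschetz type?}
\end{itemize}

\medskip

The assumptions say that $X$ looks cellular both to its derived category and to its integral homological motive. Our main result, Theorem~\ref{thm:main}, is that the answer is negative, even if all unramified cohomology of positive degree vanishes as well. The Chow motive of our variety has a non-zero summand with zero cohomology, see Corollary~\ref{cor:motive}.

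Orlov's conjecture predicted that varieties with a full exceptional collection form one stable birational class. Our second result, Theorem~\ref{thm:main2}, is that they form uncountably many. In particular, they need not be stably birational to a linear or toric quotient by a finite group, or to any variety defined over $\overline{\Q}$.

\medskip

The examples are Pfister quadric bundles over a rational threefold. They degenerate to bundles of the kind found by Colliot-Th\'el\`ene and Ojanguren~\cite{CTO}, and we use the specialization method of Voisin~\cite{V2} and Colliot-Th\'el\`ene--Pirutka~\cite{CTP} in the form due to Schreieder~\cite{Sch}. That degenerations detect variation of stable birational types is an idea of Shinder~\cite{Shi}. A variety with a cohomological but no Chow-theoretic decomposition of the diagonal was given by Ottem~\cite{Ott}. His example is a threefold, so by~\cite{G} it has no full exceptional collection. As in~\cite{LZZ}, we obtain exceptional collections from results of Elagin and of Krug, Ploog, and Sosna.

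The new ingredient is the ramification divisor of the quadric bundle. Each of its components carries the simplest possible residue, which gives the exceptional collection. Its components are glued in the pattern of a two-dimensional sphere, which excludes torsion. In the degeneration the sphere breaks in two, which produces an unramified class.

Our examples have dimension nine, and we do not claim that this is minimal. They are unirational, and they say nothing about the conjectures of~\cite{LZZ} on rational connectedness and on Fano varieties.

\section{Statement of the main result}

Varieties are complex unless another field is specified. We write $(f_1,\ldots,f_n)\in H^n(F,\Z/2)$ for a symbol over a field $F$, $\pf{f_1,\ldots,f_n}$ for the corresponding Pfister form, and $\partial$ for residues. A smooth projective variety $X$ has a {\it decomposition of the diagonal} if the class $\delta_X\in CH_0(X_{\C(X)})$ of its generic point comes from $CH_0(X)$. This property is a stable birational invariant. It holds when $X$ is retract rational and when the Chow motive $M(X)$ is of Lefschetz type.

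Fix a countable algebraically closed subfield $k_0\subset\C$ and eight numbers $a_j,b_j,c_j,d_j$, $j=1,2$, algebraically independent over $k_0$. Put
$$
p_j=b_jx+c_jxy\,,\qquad q_j=a_j+d_jy\,,\qquad r_j=a_j+c_jxy\,,\qquad
g=\prod_{j=1,2}(t-p_j)(t-q_j)(t-r_j)\,.
$$
Let $K=\C(x,y,t)$, $\alpha=(x,y)$, and $\gamma=(x,y,g)$.

\begin{theo}\label{thm:main}
The function field of the quadric $\pf{x,y,g}=0$ over $K$ has a smooth projective model $X$ over $\C$, unirational of dimension $9$, such that the following holds:
\begin{itemize}
\item[(i)] $\Db(X)$ has a full exceptional collection;
\item[(ii)] $H^*(X,\Z)$ is torsion-free and spanned by classes of algebraic cycles;
\item[(iii)] $H^i_\nr(X,\Q/\Z)=0$ for all $i>0$;
\item[(iv)] $X$ has no decomposition of the diagonal.
\end{itemize}
\end{theo}

\begin{theo}\label{thm:main2}
The variety $X$ is not stably birational to any variety defined over $k_0$. Hence in each dimension at least $9$, smooth projective varieties with a full exceptional collection fall into uncountably many stable birational classes.
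\end{theo}

\begin{cor}\label{cor:motive}
The $K$-motive of $X$ is of unit type, but $M(X)$ is not of Lefschetz type. More precisely, $M(X)\simeq M\oplus M'$, where $M$ is of Lefschetz type, $M'\ne0$, and $H^*(M',\Z)=0$.
\end{cor}
\begin{proof}
The claim on the $K$-motive follows from (i), see the proof of~\cite[Theor.\,2.2]{G}. By~(ii) and Poincar\'e duality, there are cycles $z_i$ and $z_i^*$ whose classes form dual bases of $H^*(X,\Z)$. The correspondences $z_i\times z_i^*$ are orthogonal idempotents. They split off a motive $M$ of Lefschetz type that carries all the cohomology. By (iv), $M(X)$ is not of Lefschetz type, so $M'\ne0$.
\end{proof}

In the proofs we also use a smooth projective model $V$, of dimension $6$, of the quadric
\begin{equation}\label{eq:neighbour}
u_0^2-xu_1^2-yu_2^2+xyu_3^2=gz^2
\end{equation}
over $K$. This is a Pfister neighbour of $\pf{x,y,g}$, so $V$ and $X$ are stably birational. Both are unirational, because both quadrics have a point over the rational field $K(\sqrt{x})$. The exceptional collection is constructed on $X$, while cohomology is first computed on $V$.

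\section{The base threefold}\label{sec:base}

In this section, we construct a model $B$ of $K$ and describe the ramification of $\gamma$ on it.

Call a Brauer class over the function field $F$ of a surface {\it toric} if it equals $(u,v)$ with $F=\C(u,v)$. A valuation is {\it monomial} in given variables if its value on a polynomial is the least value of its terms.

\begin{lemma}\label{lem:toric}
The residue of a toric class $(u,v)$ at a divisorial valuation is non-zero if and only if the valuation is monomial in $u,v$. In this case the residue field is $\C(w)$ and the residue is $(w)$ for some $w$.
\end{lemma}
\begin{proof}
If $u$ and $v$ are units, the residue vanishes. Otherwise, after a monomial change of variables, $v$ is a unit and $u$ has value $m>0$, and the residue is $m(\bar v)$. It vanishes if $\bar v$ is constant. If $\bar v$ is not constant, then the valuation is monomial, $m=1$, and the residue field is $\C(\bar v)$.
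\end{proof}

Regard $p_j,q_j,r_j$ as sections of $\cO(1,1)$ on $\PP^1\times\PP^1$. Blow up the points $(\infty,0)$ and $(0,\infty)$. The boundary of the resulting toric surface is a hexagon $\Gamma_1,\ldots,\Gamma_6$. The sets of sections that coincide along its sides are as follows:
\begin{equation}\label{eq:table}
\begin{array}{l|l||l|l}
\Gamma_1\colon y=0&\{q_1,r_1\},\ \{q_2,r_2\}&\Gamma_4\colon y=\infty&\{p_1,r_1\},\ \{p_2,r_2\}\\
\Gamma_2\text{ over }(\infty,0)&\{q_1,q_2,r_1,r_2\}&\Gamma_5\text{ over }(0,\infty)&\{p_1,p_2,r_1,r_2\}\\
\Gamma_3\colon x=\infty&\{q_1,q_2\}&\Gamma_6\colon x=0&\{p_1,p_2\}
\end{array}
\end{equation}
Near a node of the hexagon, the difference of two sections is a unit times the product of the equations of those sides along which they coincide. At the origin this is clear from the definitions. At the two nodes on $\Gamma_2$ it follows from the local expressions
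\begin{equation}\label{eq:corner}
p_j=b_j+c_jy\,,\qquad q_j=x'(a_j+d_jy)\,,\qquad r_j=a_jx'+c_jy\,,\qquad x'=1/x\,.
\end{equation}
The other nodes are obtained by the symmetry $(x,y)\mapsto(1/x,1/y)$, which exchanges the roles of $p_j$ and $q_j$.

All fifteen differences have bidegree $(1,1)$, so their zero curves have rational components. Blowing up points away from the six nodes, we obtain a surface $S$ on which the total transform $\Gamma$ of these curves and of the hexagon has simple normal crossings. By Lemma~\ref{lem:toric}, the class $\alpha$ is ramified on $S$ exactly along $\Gamma_1,\ldots,\Gamma_6$.

\medskip

Consider the $\PP^1$-bundle over $S$ that compactifies $\cO(1,1)$, with its six sections $t=p_j,q_j,r_j$. We separate these sections by repeatedly blowing up a curve that lies in at least two of them, and in as many of them as possible. We claim that at each stage the preimage of $\Gamma$ is reduced with simple normal crossings, the six strict transforms are sections in the smooth locus of the projection to $S$, and their differences in a local fibre coordinate are units times monomials in the equations of $\Gamma$.

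Indeed, let the centre lie over a component $\Gamma'$ of $\Gamma$, and let $I$ be the set of sections containing it. Suppose that another section meets the centre. Its differences with the members of $I$ vanish at that point but not along $\Gamma'$, so they vanish along the second branch of $\Gamma$. This contradicts the maximality of $|I|$. Thus the other sections miss the centre, and the blow-up just divides the differences within $I$ by the equation of $\Gamma'$. This proves the claim and shows that the process stops.

Call the prime divisors over $\Gamma_1,\ldots,\Gamma_6$ {\it faces}. There are $14$ of them: the six original ones, and one for each set in~\eqref{eq:table}. Call the prime divisors along which $g$ has odd order {\it sheets}. No face is a sheet, because the total number of sections and the sizes of the sets in~\eqref{eq:table} are even. So the sheets are the six sections and some divisors over the other components of $\Gamma$.

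Finally, blow up one after another all curves in which two faces over the same side meet, and all curves in which two sheets meet. Along the new divisors $\alpha$ is unramified and $g$ has even order. Denote the resulting threefold by $B$, and keep the words face, sheet, and section for the strict transforms. Let $E\subset B$ be the union of the sections and the preimage of $\Gamma$, and put $U=B\setminus E$. The divisor $E$ has simple normal crossings. Its components, its double curves, and all the centres used above are rational.

\medskip

The sheets on $B$ are pairwise disjoint. Call a curve in which two faces meet an {\it edge}. Edges are components of the fibres over the six nodes. By~\eqref{eq:table}, an edge meets either no sheet or exactly two sections. In the second case we call it {\it marked}. There are three marked edges over each node, and they pair the sections as follows:
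\begin{equation}\label{eq:pairs}
\begin{array}{ll}
\Gamma_6\cap\Gamma_1,\ \ \Gamma_1\cap\Gamma_2:&\quad p_1p_2,\ \ q_1r_1,\ \ q_2r_2\,;\\
\Gamma_2\cap\Gamma_3,\ \ \Gamma_5\cap\Gamma_6:&\quad p_1p_2,\ \ q_1q_2,\ \ r_1r_2\,;\\
\Gamma_3\cap\Gamma_4,\ \ \Gamma_4\cap\Gamma_5:&\quad q_1q_2,\ \ p_1r_1,\ \ p_2r_2\,.
\end{array}
\end{equation}
Let $\Sigma$ be the cell complex with a vertex for each face, a $1$-cell for each marked edge, and a hexagonal $2$-cell for each section, attached along the faces and edges that this section meets.

\begin{lemma}\label{lem:sphere}
The complex $\Sigma$ is a two-dimensional sphere.
\end{lemma}
\begin{proof}
Each $1$-cell lies on two $2$-cells. Each face meets two sections, except for one face over each of $\Gamma_2,\Gamma_3,\Gamma_5,\Gamma_6$, which meets four. These four are paired differently over the two ends of the side. Hence the link of every vertex is a circle, and $\Sigma$ is a closed surface. It is connected by~\eqref{eq:pairs}, and its Euler characteristic is $14-18+6=2$.
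\end{proof}

\begin{lemma}\label{lem:residues}
Let $D\subset B$ be a prime divisor. The residue $\partial_D\gamma$ is toric if $D$ is a face or a section, and is zero otherwise. If $D$ is a component of $E$ and is not a face, then $\alpha|_D$ is toric or zero.
\end{lemma}
\begin{proof}
Suppose that $D$ is not a face. Then $\partial_D\gamma$ equals $\alpha|_D$ if $D$ is a sheet, and vanishes otherwise. On a section we have $\alpha|_D=(x,y)$. On the divisor that separates faces $a'=0$ and $a''=0$ over $\Gamma_k$ we have $\alpha|_D=(a'/a'',b)$, where $b$ is the toric coordinate on $\Gamma_k$. On the remaining components of $E$ the class $\alpha|_D$ is pulled back from a curve or a point of $S$, so it vanishes.

Let $D$ be a face over $\Gamma_k$, with fibre coordinate $\tau$. Then $\partial_D\gamma=\big(b,c(b)\prod_i(\tau-\tau_i)\big)$, where the $\tau_i\in\C(b)$ correspond to the sections that meet $D$. The factor $c(b)$ can be dropped by Tsen's theorem. If there are two sections, we get the toric class $\big(b,(\tau-\tau_1)/(\tau-\tau_2)\big)$.

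Consider the face over $\Gamma_6$ with four sections. Here $b=y$, and the $\tau_i$ are $a_j$ and $a_j+d_jy$. Put
$$
\mu=\frac{\tau-a_1}{\tau-a_2}\,,\qquad\lambda=\mu\cdot\frac{\tau-a_1-d_1y}{\tau-a_2-d_2y}\,.
\qquad\text{Then}\qquad y=\frac{(a_2-a_1)(\mu^2-\lambda)}{(\mu-1)(d_1\mu-d_2\lambda)}\,.
$$
Thus $\C(D)=\C(\mu,\lambda)=\C(\xi,\lambda)$, where $\xi=(d_1\mu-d_2\lambda)/(\mu-1)$. Since $(\mu^2-\lambda,\lambda)=0$, we obtain $\partial_D\gamma=(y,\lambda)=(\xi,\lambda)$. Over $\Gamma_2$, formula~\eqref{eq:corner} gives the values $a_j$ and $a_j+c_jb$ with $b=y/x'$, so the same computation applies. The sides $\Gamma_3$ and $\Gamma_5$ follow by symmetry.
\end{proof}

\begin{lemma}\label{lem:form}
The form $\pf{x,y}$ extends to a quadratic form $N$ on a vector bundle over $B$ that is analytically locally equal to
$$
N=u_0^2-au_1^2-bu_2^2+abu_3^2\,.
$$
Here $a$ and $b$ are equations of the faces through the given point, and are replaced by $1$ when there are fewer than two faces.
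\end{lemma}
\begin{proof}
On the toric surface, take the diagonal form on the four eigensheaves of the cover $(x,y)\mapsto(x^2,y^2)$, and pull it back. The required shape is lost in two situations only. The first is the blow-up of a smooth point of the hexagon. Near this point $N=v_0v_1-aw_0w_1$, and $a$ becomes $a'e$, where $e$ is the equation of the exceptional curve. We enlarge the bundle so that $ew_0$ becomes a coordinate. The second is the separation of two faces, where $a$ becomes $a'a''e^2$. We enlarge the bundle so that $eu_1$ and $eu_3$ become coordinates. This does not depend on choices, because the corresponding subbundle is the generic kernel of $N$ along $e=0$.
\end{proof}

\section{Construction of the exceptional collection}

In this section, we construct $X$ by resolving a quotient by $(\Z/2)^3$.

By the root stack along a simple normal crossing divisor we mean the stack of square roots of all its components. Taking a square root along a smooth divisor adds the derived category of this divisor as a semi-orthogonal component~\cite[Theor.\,4.7]{BLS}. Applied to a gerbe, this gives the same statement for twisted sheaves. We also use Orlov's blow-up formula~\cite{Orl} and Elagin's results~\cite{El1,El2}: a semi-orthogonal decomposition preserved by a finite group induces one of the equivariant category, and an invariant full exceptional collection induces an equivariant one.

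\begin{lemma}\label{lem:twisted}
Let $D\to T$ be a birational morphism of smooth projective surfaces, where $T$ is toric with coordinates $u,v$. Let $C\subset D$ be a simple normal crossing divisor with rational components that contains the ramification of $\beta=(u,v)$, and let $\cD$ be the root stack along $C$. Then $\Db(\cD,\beta)$ has a full exceptional collection.
\end{lemma}
\begin{proof}
By purity, $\beta$ extends uniquely to a Brauer class on $\cD$. A component of $C$ along which $\beta$ is unramified contributes the derived category of a root stack of $\PP^1$. This category has a full exceptional collection, the twist being trivial by Tsen's theorem. So we may assume that $C$ is the ramification divisor. After toric blow-ups of $T$, we may also assume that $D\to T$ is an isomorphism over the torus-fixed points. Then $C$ is the strict transform of the toric boundary.

If $D=T$, the squaring map gives $\cD\simeq[T/\mu_2^2]$, and $\beta$ comes from the dihedral central extension of $\mu_2^2$. The twisted category is a direct summand of the equivariant category of $T$ for the dihedral group. Since $T$ has a full exceptional collection, which is torus-invariant, Elagin's result applies.

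We proceed by induction on the number of blow-ups. For a point outside $C$ use Orlov's formula. For a smooth point of $C$ we use a functor that appears in Kawamata's work~\cite{Kaw}. Let $\cD'$ be the root stack of the blow-up along the strict transform of $C$, and let $\cD''$ be the root stack of $\cD'$ along the exceptional curve $R$. There are morphisms $\phi\colon\cD''\to\cD$ and $\phi'\colon\cD''\to\cD'$. We claim that $\Phi=\phi'_*\phi^*$ is fully faithful on twisted categories and that the orthogonal to its image is generated by one exceptional object.

The functor is linear over $D$ and is an equivalence outside the centre, so the claim can be checked \'etale locally at the centre. There $\beta$ is trivial. The choice of trivializations does not matter, because every line bundle on $\cD''$ is a product of pull-backs from $\cD$ and $\cD'$. The stacks $\cD$ and $\cD'$ become the open substacks $e\ne0$ and $(s,w)\ne0$ of $[\mathbb A^3/\Gm]$, where $s,w,e$ have weights $1,2,-2$. The functor $\Phi$ sends the generators $\cO$ and $\cO(-C/2)$ to $\cO$ and $\cO(1)$. For $|k|\leqslant1$, the bundle $\cO(k)$ has no higher cohomology on $\cD'$ and has the same sections on $\cD'$ as on $\cD$. Hence $\Phi$ is fully faithful. By the Koszul complex, $\cO(-1),\cO,\cO(1)$ generate $\Db(\cD')$. The cone of $e\colon\cO(1)\to\cO(-1)$ is $\cO_R(-1)$, where $R=\PP(1,2)$. It is exceptional and right orthogonal to $\cO$ and $\cO(1)$, because $\cO_R(-1)$ and $\cO_R(-2)$ are acyclic.
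\end{proof}

We will keep track of classes in the Grothendieck ring of stacks with affine stabilizers. By~\cite{Ek}, it is obtained from the Grothendieck ring of varieties by inverting $\Le=\{\mathbb A^1\}$ and all $\Le^n-1$, and $\{B\mu_2\}=1$ in it.

\begin{lemma}\label{lem:mckay}
Let an elementary abelian $2$-group $G$ act faithfully on a smooth projective variety $Y$. Suppose that
\begin{itemize}
\item[(a)] for each point of $Y$, no non-trivial character of its stabilizer has multiplicity exactly one in the tangent space;
\item[(b)] for each subgroup $H\subset G$, the stack $[Y^H/(G/H)]$ has a full exceptional collection.
\end{itemize}
Then $Y/G$ has a projective resolution $X$ with a full exceptional collection. Moreover, $\{X\}-\{[Y/G]\}$ is a $\Z[\Le]$-linear combination of classes of connected components of the stacks in (b) with $H\ne1$.
\end{lemma}
\begin{proof}
We use induction on $|G|$. Write $G=G_1\times\langle\sigma\rangle$. Let $Y^\flat$ be the quotient by $\sigma$ of the blow-up of $Y$ along $Y^\sigma$. It is a smooth projective $G_1$-variety. By (a), each component of $Y^\sigma$ has codimension $c\geqslant2$. By~\cite[Theor.\,4.1]{KPS}, the category $\Db(Y^\flat)$ has a semi-orthogonal decomposition into $\Db([Y/\sigma])$ and $c-2$ copies of the derived category of each such component. This statement is local over $Y/\sigma$, so different values of $c$ are allowed. The functors involved are $G_1$-equivariant, so $[Y^\flat/G_1]$ has a full exceptional collection. Its class is obtained from $\{[Y/G]\}$ by adding $\Le+\ldots+\Le^{c-1}$ times the class of each component of $[Y^\sigma/G_1]$.

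It remains to describe the fixed loci in $Y^\flat$. Let $H\subset G_1$. Outside the exceptional divisor, an $H$-fixed point is the image of a point of $Y$ fixed by a unique complement $H'$ to $\langle\sigma\rangle$ in $H\times\langle\sigma\rangle$. On the exceptional divisor, it is an eigenline of $H\times\langle\sigma\rangle$ on which $\sigma$ acts by $-1$. The kernel of its character is again such a complement $H'$, and the line is tangent to $Y^{H'}$. In both cases the tangent space to $Y^\flat$ is isomorphic, as a representation of $H\simeq H'$, to the tangent space to $Y$. This gives (a) for $Y^\flat$.

It also shows that $(Y^\flat)^H$ is the disjoint union over all $H'$ of the varieties $(Y^{H'}_\circ)^\flat$, where $Y_\circ^{H'}$ is the union of the components of $Y^{H'}$ not contained in $Y^\sigma$. The first paragraph applies to $Y_\circ^{H'}$ with the group $G/H'$. This gives (b) for $Y^\flat$, and also the required expression for the classes of its fixed loci.
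\end{proof}

\medskip

Let $G=(\Z/2)^3$ be the Galois group of $K(\sqrt x,\sqrt y,\sqrt g)$ over $K$. We modify $B$ in two steps.

First, blow up points until each face and each section has a morphism to a toric surface as in Lemma~\ref{lem:twisted}, with $\beta$ the residue of $\gamma$. This is possible by Lemma~\ref{lem:residues}. At the centre of such a blow-up, $x,y,g$ are, up to squares, units times monomials in local coordinates $z_1,z_2,z_3$. So the residue of $\gamma$ on the new plane is $0$ or $(z_2/z_1,z_3/z_1)$, and the new planes need no further treatment.

Second, blow up the double curves of the branch divisor at which the two inertia groups coincide, and then the triple points at which the three inertia groups are dependent. The new divisors have trivial inertia, so this process stops.

We obtain a threefold $B'\supset U$ on which the inertia groups of the branch components through any point are independent. Hence the $G$-cover $\widetilde B\to B'$ is smooth, and $\cB=[\widetilde B/G]$ is the root stack along the branch divisor. The divisor $E'=B'\setminus U$ has simple normal crossings, with rational components and rational double curves.

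For $H\subset G$, let $Q_H$ be the quadric $\sum_\chi u_\chi^2=0$ in the projectivized regular representation of $G/H$, where $\chi$ runs over the characters. Its twist by a $G/H$-torsor is the Pfister quadric of this torsor. Put $Q=Q_{\{1\}}$ and $Y=\widetilde B\times Q$. Then $Y/G$ is birational to the quadric $\pf{x,y,g}=0$. The fixed locus $Q^H$ is a disjoint union of $|H|$ copies of $Q_H$.

\begin{prop}\label{prop:collection}
The variety $Y$ satisfies the assumptions of Lemma~\ref{lem:mckay}.
\end{prop}
\begin{proof}
Since $Q^G$ is empty, the stabilizer $H$ of a point has order at most $4$. Each non-trivial character of $H$ has multiplicity $8/|H|\geqslant2$ in the tangent space to $Q$. This proves (a).

The stack $\cB$ has a full exceptional collection, because $B'$ and all the strata of the branch divisor have one. Since $G\subset SO_8$, it preserves each member of Kapranov's collection~\cite{Kap} on $Q$. Hence $\Db([Y/G])$ decomposes into six copies of $\Db(\cB)$ and two twisted copies. Generically the two twists are the Clifford invariant of $\pf{x,y,g}$, which is trivial. So they are trivial, and (b) holds for $H=1$.

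Let $H\ne1$. The two-dimensional part of $\widetilde B^H$ lies over the components $D\subset E'$ with inertia group $H$. The quotient by $G/H$ of the preimage of $D$ is the root stack $\cD$ of $D$ along the other branch components. The corresponding components of $[Y^H/(G/H)]$ are quadric surface bundles over $\cD$, and both rulings have Brauer class $\beta=\partial_D\gamma$. Their derived categories decompose into two copies of $\Db(\cD)$ and two copies of $\Db(\cD,\beta)$. All of these have full exceptional collections; for $\beta\ne0$ this is Lemma~\ref{lem:twisted}.

Every other component of $\widetilde B^H$ is a point or lies over a double curve $C\subset D$ with inertia group of order $4$. The reduced preimage of $C$ is the double cover with class $\partial_C\partial_D\gamma$. Its components are rational by Lemma~\ref{lem:toric}. So the remaining components of $Y^H$ are products of copies of $\PP^1$, with each factor preserved by the stabilizer, and Elagin's result applies.
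\end{proof}

From now on, $X$ is the resolution of $Y/G$ given by Lemma~\ref{lem:mckay}. It has a full exceptional collection.

\section{Cohomology of the auxiliary sixfold}

In this section, we construct the model $V$ and compute its cohomology in low degrees.

Let $V_0\to B$ be the quadric bundle $N(u)=gz^2$, where $N$ is as in Lemma~\ref{lem:form} and the coordinate $z$ is scaled so that $g$ becomes a local equation of the union of the sheets. Its singular locus is a union of smooth surfaces $Z_D$, one for each face $D$. The surface $Z_D$ is the double cover of $D$ given by $\sqrt b$, where $b$ is the toric coordinate on the side below $D$. In particular, $Z_D$ is rational. Let $V$ be obtained by blowing up the surfaces $Z_D$ one after another, and let $f\colon V\to B$ be the projection.

Here is the local picture. Near a point of only one face $a=0$, the equation of $V_0$ is
\begin{equation}\label{eq:face}
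v_0v_1-aw_0w_1=gz^2\,.
\end{equation}
The two points of $Z_D$ in a fibre are given by $v_0=v_1=z=w_0w_1=0$. The blow-up is smooth, and the exceptional fibres are the quadrics $v_0v_1-aw_i=gz^2$ in $\PP^4$.

Near an edge $D\cap D'$, given by $a=b=0$, put $u_3=1$, $\bar a=a-u_2^2$, and $\bar b=b-u_1^2$. The equation becomes
$$
\bar a\bar b+u_0^2=u_1^2u_2^2+gz^2\,.
$$
The surfaces $Z_D$ and $Z_{D'}$ are given by $\bar a=\bar b=u_0=z=0$ together with $u_2=0$ and $u_1=0$, respectively. We always denote by $D$ the face whose surface is blown up first. After this blow-up the only singular chart is $\bar a\bar b+u_0^2=u_1^2+gz^2$, and the second blow-up resolves it. The exceptional fibre over a point of $Z_D\cap Z_{D'}$ is $F_1\cup F_2$. Here $F_2\subset\PP^4$ is the quadric with the last equation, and $F_1$ is a $\PP^1$-bundle over the quadric surface $F_1\cap F_2=F_2\cap\{u_1=0\}$.

Thus $V$ is smooth. The fibres of $V_0$ and the exceptional fibres are paved by affine spaces. So a fibre of $f$ has free homology, concentrated in even degrees and generated by algebraic cycles. In positive degree, this homology is an extension of that of the fibre of $V_0$ by that of the exceptional fibres. The exceptional divisors restrict to a basis of $H^2$ of each exceptional fibre, which gives an exact sequence
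\begin{equation}\label{eq:R2}
0\longrightarrow\Z_B\longrightarrow R^2f_*\Z\longrightarrow\bigoplus_D(Z_D\to B)_*\Z\longrightarrow0\,.
\end{equation}

\begin{lemma}\label{lem:R4}
The group $H^1(B,R^4f_*\Z)$ is torsion-free.
\end{lemma}
\begin{proof}
We have to show that for each prime $\ell$, every global section of $R^4f_*\Z/\ell$ lifts to $R^4f_*\Z$. Stratify $B$ by faces and sheets. A section of $R^4f_*\Lambda$ is a family of homomorphisms from $H_4$ of the fibres to $\Lambda$ that is locally constant along strata and compatible with specialization. For each stratum we give a basis of $H_4$ and express in it the classes that specialize from larger strata.

\smallskip

(1) Over the open stratum, the basis is the hyperplane section $\theta$.

(2) Over a sheet, the basis consists of the planes $\Pi^\pm$ of the two rulings, and $\theta=\Pi^++\Pi^-$. They have no monodromy, because the discriminant of $N$ is a square.

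(3) Over a face, the basis consists of the strict transform $\pi$ of the plane $v_0=z=0$ and the hyperplane sections $\kappa,\kappa'$ of the two exceptional quadrics. Monodromy exchanges $\kappa$ and $\kappa'$. Specializing the hyperplane section $v_0=0$ of~\eqref{eq:face}, we get $\theta=2\pi+\kappa+\kappa'$.

(4) Over the intersection of a face and a sheet, the exceptional quadrics have rank $4$. The basis is $\pi,\varepsilon^\pm,\varepsilon'^{\pm}$, where the last four classes are planes with $\kappa=\varepsilon^++\varepsilon^-$ and $\kappa'=\varepsilon'^++\varepsilon'^-$. They can be labelled so that
$$
\Pi^\pm=\pi+\varepsilon^\pm+\varepsilon'^\pm\,.
$$
Indeed, the plane $v_0=w_0=0$ specializes to its strict transform plus the plane $v_0=w_0=0$ of one exceptional quadric. Inside the component $v_0=0$ of the fibre, this strict transform is equivalent to $\pi$ plus the plane $v_0=a=0$ of the other exceptional quadric. The plane $v_0=w_1=0$ is treated symmetrically. By the displayed formula, monodromy preserves the signs.

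(5) Over an edge $D\cap D'$, the classes $\kappa$ and $\kappa'$ of either face coincide. The basis is $\pi_{D'},\kappa_{D'},s,s'$, where $s,s'\subset F_1$ are the $\PP^1$-bundles over lines of the two rulings of $F_1\cap F_2$. The classes $\kappa_D$ and $\kappa_{D'}$ are the two disjoint sections of $F_1$, so $\kappa_D=\kappa_{D'}+s+s'$. Comparing the two expressions for $\theta$, we get $\pi_D+\kappa_D=\pi_{D'}+\kappa_{D'}$. Monodromy exchanges $s$ and $s'$ exactly when the edge is marked.

(6) Over a point where an edge meets a section, $s=s'$, and $\varepsilon^\pm=\varepsilon'^\pm$ for either face. The basis is $\pi_{D'},\varepsilon_{D'}^\pm,s$. Comparing the two expressions for $\Pi^\pm$, we get $\varepsilon_D^\pm=\varepsilon_{D'}^\pm+s$.

\smallskip

Take a section with coefficients in $\Lambda$. By (5) and the connectedness of $\Sigma$, its value $\nu$ on $\pi_D+\kappa_D$ does not depend on $D$. Subtracting $\nu$ times the square of the hyperplane class, we may assume that $\nu=0$, and then the value on $\theta$ is zero. Such a section is determined by its values $k_D$ on $\kappa_D$, its values $n_A$ on $\Pi^+$ over the sheets $A$, and its values on the classes $\varepsilon^+,\varepsilon'^+,s,s'$.

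If $A$ is one of the six sections, the preimage of $A\cap D$ in $Z_D$ is connected, so $\varepsilon^+$ and $\varepsilon'^+$ have the same value $m_{A,D}$. Denote by $s_e$ the value on $s$ over a marked edge $e$. The conditions at $e\subset D\cap D'$ and at its points on sections $A$ are
\begin{equation}\label{eq:system}
k_D-k_{D'}=2s_e\,,\qquad m_{A,D}-m_{A,D'}=s_e\,.
\end{equation}
The remaining conditions only determine further unknowns. For each of the six sections they read $n_A=2m_{A,D}-k_D$, which is independent of $D$ by~\eqref{eq:system}. If $A$ is another sheet, then $Z_D$ splits over each component of $A\cap D$, and (4) determines the value on $\varepsilon'^+$ from an arbitrary value on $\varepsilon^+$. Over an unmarked edge, (5) determines the value on $s'$ from an arbitrary value on $s$.

So it is enough to lift solutions of~\eqref{eq:system}. By the second equation, $(s_e)$ is a $1$-cocycle on $\Sigma$. By Lemma~\ref{lem:sphere}, the general solution over any $\Lambda$ is therefore
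$$
s_e=\rho_D-\rho_{D'}\,,\qquad k_D=2\rho_D+c\,,\qquad m_{A,D}=\rho_D+c_A\,,
$$
with arbitrary $\rho_D,c,c_A\in\Lambda$. It lifts from $\Z/\ell$ to $\Z$.
\end{proof}

\begin{prop}\label{prop:low}
We have $H^1(V,\Z)=H^3(V,\Z)=0$, and $H^i(V,\Z)$ is torsion-free for $i\leqslant5$. The group $H^{10}(V,\Z)$ is spanned by classes of curves.
\end{prop}
\begin{proof}
The varieties $B$ and $Z_D$ have torsion-free cohomology concentrated in even degrees. By~\eqref{eq:R2}, so does the sheaf $R^2f_*\Z$. The odd direct images vanish, and $H^0(B,R^4f_*\Z)$ is torsion-free. The Leray spectral sequence now gives the claim in degrees at most $4$, and it embeds $H^5(V,\Z)$ into $H^1(B,R^4f_*\Z)$.

For the last claim, let a class in $H^2(V,\Z/\ell)$ vanish on all curves. It vanishes on the fibres of $f$, so it comes from $B$. By Tsen's theorem, every curve in $B$ is the birational image of a curve in $V$. Since curves span $H_2(B,\Z)$, the class is zero. Hence curves span $H_2(V,\Z)\simeq H^{10}(V,\Z)$.
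\end{proof}

\begin{prop}\label{prop:nr}
We have $H^i_\nr(V,\Q/\Z)=H^i_\nr(X,\Q/\Z)=0$ for all $i>0$.
\end{prop}
\begin{proof}
These groups are stable birational invariants. For $i\leqslant2$ they vanish by unirationality and Proposition~\ref{prop:low}. By a theorem of Kahn and Sujatha~\cite{KS}, in characteristic zero the unramified cohomology of a Pfister quadric with coefficients in $\Q/\Z$ comes from the ground field. Since $K$ has cohomological dimension $3$, it remains to consider a class $\zeta\in H^3(K,\Q/\Z)$ that is unramified on $V$.

Let $D\subset B$ be a prime divisor. The fibre of $V_0$ over $\C(D)$ is a smooth quadric threefold, or a cone over the quadric surface of $\alpha|_D$, or a cone over the conic of $(b,g)$. In each case the kernel of the map from $\Br(\C(D))$ to the Brauer group of its function field is generated by $\partial_D\gamma$. Hence $\partial_D\zeta=\epsilon_D\,\partial_D\gamma$ with $\epsilon_D\in\Z/2$.

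If a section $A$ meets a face $D$, then the second residues of $\gamma$ along $A\cap D$ are non-zero by Lemma~\ref{lem:toric}. The second residues of $\zeta$ along this curve add up to zero, so $\epsilon_A=\epsilon_D$. As $\Sigma$ is connected, either $\zeta$ or $\zeta-\gamma$ is unramified on the rational variety $B$, and so is zero. Finally, $\gamma$ vanishes in $\C(V)$.
\end{proof}

\section{Absence of torsion and of non-algebraic classes}

In this section, we prove part (ii) of Theorem~\ref{thm:main}. We pass information between $X$ and $V$ through additive invariants, following an idea of Ekedahl~\cite{Ek}.

Let $\cN$ be the module spanned by the classes of points and curves over the ring obtained from $\Z[\Le]$ by inverting $\Le$ and all $\Le^n-1$. It contains the classes of rational surfaces and, by Tsen's theorem, of quadric bundles over curves. It also contains the class of any conic bundle over a rational surface whose generic Brauer class is zero or toric. Indeed, modulo bundles over curves, the toric case is the variety $z_0^2=uz_1^2+vz_2^2$ in $\Gm^2\times\PP^2$, whose class is a polynomial in $\Le$.

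\begin{lemma}\label{lem:compare}
We have $\{X\}\equiv\{\PP^3\}\{V\}$ modulo $\cN$.
\end{lemma}
\begin{proof}
A relation between classes that holds over the residue field of each point of a base also holds for the total spaces, by spreading out. We use this without further mention. Let $V_U$, $Q_U$, $C_U$ be the bundles over $U$ given by~\eqref{eq:neighbour}, by $\pf{x,y,g}$, and by the conic of $\alpha$.

\smallskip

{\it Step 1: $\{V\}\equiv\{V_U\}$.} Consider the fibre of $f$ over the generic point of a component $D\subset E$. If it is smooth, it is isotropic because $\C(D)$ is a $C_2$-field, and its class is $1+\Le^3+\Le\{C\}$, where $C$ is the conic of $\alpha|_D$. If $D$ is a sheet, the fibre is a cone over $C\times C$, and $\{C\times C\}=\{\PP^1\}\{C\}$. If $D$ is a face, it is a cone over the conic of $\partial_D\gamma$ in which the generic point of $Z_D$ is replaced by a split quadric. All these contribute to $\cN$ by Lemma~\ref{lem:residues}. So do the fibres over curves and points, which are made of quadrics and line bundles over quadrics.

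\smallskip

{\it Step 2: $\{X\}\equiv\{Q_U\}$.} Let $W$ be a locally closed stratum of $E'$, with inertia group $I$ and reduced preimage $\widetilde W\subset\widetilde B$. By Lemma~\ref{lem:mckay}, it is enough to show that the class of $[(\widetilde W\times Q_H)/(G/H)]$ lies in $\cN$ for each $H\subset I$ of order at most $2$. (For $|H|=4$, the components of $[Y^H/(G/H)]$ have dimension at most one.)

Split $G/H\simeq I/H\times G/I$, where $I/H\simeq\mu_2^r\subset\Gm^r$. Passing to the induced $\Gm^r$-torsor multiplies the class by $(\Le-1)^r$. It gives the quadric bundle of the form $\pf{t_1,\ldots,t_r}\otimes\varphi$ over $W\times\Gm^r$, where $\varphi$ is the Pfister form of the $G/I$-torsor $\widetilde W\to W$.

Let $\psi$ be a Pfister form over a field, with quadric $P_\psi$. It is hyperbolic at each point of $P_\psi$, so $\{P_\psi\}^2\in\Z[\Le]\{P_\psi\}$. By projecting to the coordinates $(u:v)$, we see that the variety $\psi(u)=t\psi(v)$, $t\in\Gm$, has class in $\Z[\Le]+\Z[\Le]\{P_\psi\}$. Applying this $r$ times, we are left with the classes of $W$ and of the bundle $P_\varphi$ over $W$. They lie in $\cN$ if $\dim W\leqslant1$. If $W$ is a surface, then generically $\varphi$ is either a three-fold Pfister form, hence hyperbolic, or the two-fold form of the residue of $\gamma$, which is zero or toric. So they lie in $\cN$ again.

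\smallskip

{\it Step 3: $\{Q_U\}\equiv\{\PP^3\}\{V_U\}$.} The variety $U$ is the complement of six disjoint sections in a $\PP^1$-bundle over an open subset of $S$, so $\{C_U\}\in\cN$. Now work over the residue field of a point of $U$, modulo $\Z[\Le]\{C\}$. The quadric surface $N=0$ is $C\times C$, so the quadric~\eqref{eq:neighbour} is congruent to the affine variety $P$ given by $N(w)=g$.

The Pfister quadric is $N(u)=gN(v)$. Its closed part $N(v)=0$ is the join of two copies of $C\times C$, which is congruent to zero. The quaternionic substitution $u=wv$ identifies the open part with $P\times\big(\PP^3\setminus(C\times C)\big)$. This is congruent to $\{P\}\{\PP^3\}$, because $P$ becomes isomorphic to $SL_2$ at each point of $C$.
\end{proof}

Let $ku$ be connective topological $K$-theory, and let $H^{2i}_\alg$ denote the span of algebraic classes in $H^{2i}(-,\Z)$. To a smooth projective variety attach four series in $\mathbb R((z^{-1}))$:
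$$
\begin{array}{ll}
\mathbf h=\sum_i\log\big|H^i(-,\Z)_\tors\big|\,z^i\,,\qquad&\mathbf k=\sum_i\log\big|ku^i(-)_\tors\big|\,z^i\,,\\[2mm]
\mathbf r=\sum_i\rk\big(H^{2i}/H^{2i}_\alg\big)\,z^{2i}\,,&\mathbf a=\sum_i\log\big|(H^{2i}/H^{2i}_\alg)_\tors\big|\,z^{2i}\,.
\end{array}
$$
By the projective bundle and blow-up formulas and Bittner's presentation~\cite{Bit}, each of them extends additively to the Grothendieck ring of varieties, with $\Le$ acting as $z^2$. Hence each extends to the ring of stacks. They vanish on points and curves, so by Lemma~\ref{lem:compare},
\begin{equation}\label{eq:transfer}
\mathbf f(X)=(1+z^2+z^4+z^6)\,\mathbf f(V)\qquad\text{for }\ \mathbf f=\mathbf h,\mathbf k,\mathbf r,\mathbf a\,.
\end{equation}
Note that all coefficients here are non-negative.

Since $X$ has a full exceptional collection, $K_0(X)\simeq K^0_{top}(X)$ is free of finite rank, $K^1_{top}(X)=0$, and the rational Chow motive of $X$ is of Lefschetz type, see~\cite[Lem.\,5.2, Prop.\,3.2]{G}.

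\begin{prop}\label{prop:torsionfree}
The cohomology $H^*(X,\Z)$ is torsion-free.
\end{prop}
\begin{proof}
For $i\leqslant0$ we have $ku^i=K^i_{top}$. So~\eqref{eq:transfer} for $\mathbf k$ shows that $K^*_{top}(V)$ is torsion-free. Also $\mathbf r(X)=0$, so $\mathbf r(V)=0$. The torsion of $H^4(V,\Z)/H^4_\alg$ is a quotient of $H^3_\nr(V,\Q/\Z)$ by~\cite[Th\'eor.\,3.7]{CTV}. Hence by Proposition~\ref{prop:nr}, all classes in $H^4(V,\Z)$ are algebraic. The same holds in degrees $0$ and $2$.

By Proposition~\ref{prop:low} and Poincar\'e duality, $H^9(V,\Z)=H^{11}(V,\Z)=0$, and torsion can occur only in degrees $6$ and $7$, where the two torsion groups are dual to each other. Consider the Atiyah--Hirzebruch spectral sequence of $V$. The differentials into $H^7$ vanish, because algebraic classes are permanent cycles~\cite{AH}. The differentials out of $H^7$ vanish, because their images are torsion. Thus $H^7(V,\Z)$ is the last non-zero step of the filtration on $K^1_{top}(V)$, if it is non-zero at all, and so it is torsion-free. Therefore $\mathbf h(V)=0$, and $\mathbf h(X)=0$ by~\eqref{eq:transfer}.
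\end{proof}

\begin{prop}\label{prop:algebraic}
The cohomology $H^*(X,\Z)$ is spanned by classes of algebraic cycles.
\end{prop}
\begin{proof}
The Atiyah--Hirzebruch spectral sequence of $X$ degenerates by Proposition~\ref{prop:torsionfree}, and the odd cohomology vanishes.

A homologically trivial cycle of codimension $i\leqslant3$ on $X$ is algebraically trivial. For $i=1$ this is classical. For $i=2$ it is a theorem of Bloch and Srinivas~\cite{BS}, since $CH_0(X)=\Z$. For $i=3$, the cycle is torsion and $H^5(X,\Z)=0$. In this situation, by a theorem of Voisin~\cite{V1}, homologically trivial torsion cycles modulo algebraic equivalence form a quotient of $H^4_\nr(X,\Q/\Z)$, which is zero by Proposition~\ref{prop:nr}.

Algebraically trivial cycles form a divisible group. So they map to zero in the finitely generated group $\gr^i_FK_0(X)$, where $F$ is the filtration by codimension of support. Since $CH^i(X)\to\gr^i_FK_0(X)$ is surjective, the map $\gr^i_FK_0(X)\to H^{2i}(X,\Z)$ is injective for $i\leqslant3$. By induction, $F^iK_0(X)$ coincides with the $2i$-th step of the topological filtration for $i\leqslant4$. Hence $H^{2i}(X,\Z)$ is algebraic for $i\leqslant4$.

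By~\eqref{eq:transfer}, the series $\mathbf a(V)$ has no terms of degree at most $8$. By Proposition~\ref{prop:low}, it has none of degree $10$, and clearly it has none of degree $12$. So $\mathbf a(V)=0$ and $\mathbf a(X)=0$. Together with $\mathbf r(X)=0$, this proves the proposition.
\end{proof}

\section{Absence of a decomposition of the diagonal}

In this section, we let the sections $r_1$ and $r_2$ collide and finish the proofs. Let $W\subset\PP^3\times\PP^4$ be the hypersurface obtained by homogenizing~\eqref{eq:neighbour}. It is birational to $V$.

\begin{lemma}\label{lem:limit}
Let $k\subset\C$ be an algebraically closed field. Let $W_0$ be the hypersurface given by non-zero parameters in $k$ with $a_1=a_2$, $c_1=c_2$, $b_1\ne b_2$, $d_1\ne d_2$. Put $w=(t-p_1)/(t-p_2)$. Then $\eta=(x,y,w)$ is a non-zero element of $H^3_\nr(k(W_0)/k,\Z/2)$.
\end{lemma}
\begin{proof}
We follow the method of~\cite{CTO}. Put $w'=(t-q_1)/(t-q_2)$ and $\eta'=(x,y,w')$. Since $r_1=r_2$, we have $\gamma=\eta+\eta'$. Both $\eta$ and $\eta'$ are non-zero over $k(x,y,t)$, being symbols of systems of generators of this field. By Arason's theorem~\cite{Ara}, the kernel of the restriction to $k(W_0)$ is $\{0,\gamma\}$. So $\eta$ and $\eta'$ have the same non-zero image. It is now enough to show that no discrete valuation $v$ of $k(x,y,t)$ over $k$ has both $\partial_v\eta\ne0$ and $\partial_v\eta'\ne0$.

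Suppose that $v$ is such a valuation. Choose a basis of the lattice of monomials in $x,y,w$ in which two members are units. Their residue classes have a non-zero symbol, so they are algebraically independent by Tsen's theorem. Hence $v$ is monomial in $x,y,w$. In the same way, it is monomial in $x,y,w'$.

Put $m=\min\big(0,v(x),v(y),v(xy)\big)$. We have
$$
w'-1=\frac{(d_2-d_1)\,y\,(1-w)}{(p_1-q_2)-w(p_2-q_2)}\,,
$$
and each $p_i-q_j$ contains all four monomials $1,x,y,xy$. Therefore $v(w'-1)=v(y)-m$. On the other hand, $v(w'-1)=\min\big(v(w'),0\big)\leqslant0$. So $v(y)=m$, and symmetrically $v(x)=m$. Then $m\leqslant0$ and $m\leqslant2m$, whence $m=0$. Thus $v$ is trivial on $k(x,y)$, while $v(w)\ne0$ and $v(w')\ne0$. This is impossible, because $p_i\ne q_j$.
\end{proof}

\begin{prop}\label{prop:diagonal}
Let $T$ be a smooth projective variety over $k_0$ with $H^3_\nr(T_\C,\Z/2)=0$. Then there is no correspondence from $T_\C$ to $V$ that sends an element of $CH_0(T_{\C(V)})$ to $\delta_V$.
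\end{prop}
\begin{proof}
Suppose the contrary. Passing to $W$ through a common resolution, we get a cycle $\Theta$ on $T_\C\times W$ and a class $\xi\in CH_0(T_{\C(W)})$ with $\Theta_*\xi=\delta_W$.

Put $\epsilon=a_2-a_1$, and let $k\subset\C$ be the algebraic closure of
$$
k_0\big(a_1,b_1,b_2,c_1,d_1,d_2,(c_2-c_1)/\epsilon\big)\,.
$$
Then $\epsilon$ is transcendental over $k$. The variety $W$ comes from a flat projective family over $k[\epsilon]_{(\epsilon)}$, whose special fibre is an integral hypersurface $W_0$ as in Lemma~\ref{lem:limit}. By spreading out, we may assume that our relation is defined over a finite extension of $k(\epsilon)$. Since $T$ is smooth, specialization commutes with the action of correspondences from $T$, see~\cite[\S\,20.3]{Ful}. We obtain
$$
\Theta_{0*}\xi_0=\delta_{W_0}\in CH_0\big((W_0)_F\big)\,,\qquad F=k(W_0)\,,\quad\xi_0\in CH_0(T_F)\,.
$$

Let $W^\circ\subset W_0$ be the preimage of a dense open subset of $\PP^3$ over which $W_0$ is smooth. Let $W'\supset W^\circ$ be a resolution of $W_0$, and let $\Theta'$ be the closure in $T_k\times W'$ of the restriction of $\Theta_0$ to $T_k\times W^\circ$. By the localization sequence, $\delta_{W'}=\Theta'_*\xi_0+\xi'$, where $\xi'$ is supported on $(W'\setminus W^\circ)_F$.

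Apply to this equality the pairing $\langle-,\eta\rangle\colon CH_0(W'_F)\to H^3(F,\Z/2)$ of~\cite[\S\,2.4]{Mer}. The left hand side gives $\eta\ne0$. We have $\langle\Theta'_*\xi_0,\eta\rangle=\langle\xi_0,\Theta'^*\eta\rangle=0$, because $\Theta'^*\eta$ lies in $H^3_\nr(T_k,\Z/2)$, which embeds into $H^3_\nr(T_\C,\Z/2)$.

For the last term we use Schreieder's vanishing theorem~\cite[Theor.\,9.2]{Sch}. It concerns a smooth proper variety over an algebraically closed field that maps onto an $n$-dimensional base with generic fibre a smooth quadric. It says that an unramified class of degree $n$ with coefficients in $\Z/2$ that comes from the function field of the base vanishes at the generic point of every subvariety that does not dominate the base. Hence $\langle\xi',\eta\rangle=0$, and we have a contradiction.
\end{proof}

\medskip

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Lemma~\ref{lem:mckay} and Proposition~\ref{prop:collection}. Part (ii) is given by Propositions~\ref{prop:torsionfree} and~\ref{prop:algebraic}, and part (iii) by Proposition~\ref{prop:nr}. Proposition~\ref{prop:diagonal}, with $T$ a point, shows that $V$ has no decomposition of the diagonal. Since $X$ is stably birational to $V$, this proves (iv).
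\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Suppose that $X$ is stably birational to $T_\C$, where $T$ is defined over $k_0$. We may take $T$ smooth and projective. By the Merkurjev--Suslin theorem, $H^3_\nr(T_\C,\Z/2)$ embeds into $H^3_\nr(T_\C,\Q/\Z)$, which vanishes by Proposition~\ref{prop:nr}. A stable birational equivalence between $T_\C$ and $V$ gives a correspondence that induces an isomorphism on $CH_0$ over every field extension of $\C$. This contradicts Proposition~\ref{prop:diagonal}.

Any countable set of complex varieties is defined over a countable algebraically closed field $k_0$. For this $k_0$, the variety $X\times\PP^{d-9}$ has dimension $d$, has a full exceptional collection, and is stably birational to none of them. This proves the second assertion.
\end{proof}

\end{document}
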